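\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Supercritical uniqueness for Ward wave maps]{Supercritical uniqueness of weak solutions for the\\ Ward wave map and monopole equations in 2D}
\author{Claude}
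\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a distributional solution of the Ward wave map equation in $\R^{1+2}$ is determined by its Cauchy data as soon as its gradient is square integrable in space-time. This class lies half a derivative below scaling. No smallness, energy bound or energy inequality is assumed, and the result fails if $L^2$ is replaced by weak $L^2$. It follows that every such solution conserves energy. We also prove uniqueness up to gauge for $L^2$ solutions of the space-time monopole equation. Both results are reduced, by restriction to light cones, to a theorem in integral geometry: the non-abelian X-ray transform in the plane determines a compactly supported unitary connection and Higgs field of the critical regularity $L^2$ up to gauge.
\end{abstract}

\maketitle

\section{Introduction}
Let $J:\R^{1+2}\to U(n)$, and put $a_\alpha=J^{-1}\del_\alpha J$. We study the Ward wave map equation \cite{ward},
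\begin{equation}\label{ward}
 \del_ta_t-\del_xa_x-\del_ya_y=[a_t,a_y].
\end{equation}
In terms of the null forms $Q_0(f,g)=f_tg_t-\nabla f\cdot\nabla g$ and $Q_{02}(f,g)=f_tg_y-f_yg_t$, it reads
\begin{equation}\label{ward_null}
 \Box J+JQ_0(J^{-1},J)+JQ_{02}(J^{-1},J)=0.
\end{equation}
It is a gauge fixed form of the space-time monopole equation for a connection $A$ and a Higgs field $\Phi$ with values in $\mathfrak u(n)$,
\begin{equation}\label{mono}
 F_{xy}=D_t\Phi,\qquad F_{ty}=D_x\Phi,\qquad F_{tx}=-D_y\Phi,
\end{equation}
where $F_{\alpha\beta}=\del_\alpha A_\beta-\del_\beta A_\alpha+[A_\alpha,A_\beta]$ and $D_\alpha\Phi=\del_\alpha\Phi+[A_\alpha,\Phi]$. Smooth solutions of \eqref{ward} conserve the energy $E(t)=\frac12\int|\del J|^2\,dxdy$, where $\del$ is the space-time gradient. The energy is scale invariant, so the critical Sobolev exponent is $s_c=1$.

For systems with $Q_{\mu\nu}$ null forms in two dimensions, iteration in $H^s$ stops at $s>\frac54$, see Zhou \cite{zhou}. Czubak \cite{czubak:thesis} obtained this range for \eqref{ward}. Grigoryan and Nahmod \cite{GN} came arbitrarily close to scaling by taking data in the Fourier--Lebesgue spaces $\widehat H^r_s$, $s>1+\frac1r$, $1<r\le2$. The corresponding results for \eqref{mono} are in \cite{czubak,BC,tesfahun}. All of these give uniqueness within an auxiliary space of $X^{s,b}$ type. Inverse scattering gives global solutions for smooth decaying data which are small, or which satisfy spectral assumptions \cite{villarroel,FI,DTU,wu}.

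None of this controls an arbitrary weak solution. The null forms in \eqref{ward_null} are integrable as soon as $\del J\in L^2_{t,x,y}$, and one would like to know whether the equation determines the evolution in this generality. The norm $\|\del J\|_{L^2_{t,x,y}}$ scales like the $\dot H^{1/2}$ norm of the data, so the question is supercritical. For comparison, Struwe's uniqueness theorem for wave maps \cite{struwe} requires one solution to be smooth and the other to obey an energy inequality. The theorem of Masmoudi and Planchon \cite{MP} is set in the critical space, in dimensions at least four.

We work in the cone
\[
 \cC=\{(t,z):\ t>0,\ t+|z|<R\},\qquad z=x+iy.
\]
A \emph{weak solution} of \eqref{ward} is a map $J\in H^1(\cC;U(n))$ which solves the equation in distributions. A weak solution of \eqref{mono} is a distributional solution with $A,\Phi\in L^2(\cC)$. Weak solutions have Cauchy data on the base of the cone, see Section \ref{sec2}. Our main results are as follows.

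\begin{theorem}[Uniqueness for Ward]\label{main_ward}
Two weak solutions of \eqref{ward} in $\cC$ with the same Cauchy data $(J,\del_tJ)|_{t=0}$ are equal.
\end{theorem}

\begin{theorem}[Uniqueness for monopoles]\label{main_mono}
Let $(A,\Phi)$ and $(\wt A,\wt\Phi)$ be weak solutions of \eqref{mono} in $\cC$ with the same Cauchy data $(A_x,A_y,\Phi)|_{t=0}$. Then there is $g\in H^1(\cC;U(n))$ with $g|_{t=0}=I$ such that
\begin{equation}\label{gauge}
 \wt A=g^{-1}Ag+g^{-1}dg,\qquad \wt\Phi=g^{-1}\Phi g.
\end{equation}
\end{theorem}

The spaces used in \cite{czubak:thesis,GN} embed in $H^1$, so the solutions constructed there are unique among all weak solutions. Theorem \ref{main_ward} also shows that a weak solution is more regular than its definition requires.

\begin{cor}[Conservation of energy]\label{energy}
Let $J\in H^1_{loc}((T_1,T_2)\times\R^2;U(n))$ solve \eqref{ward} in distributions. Then $\del J\in C((T_1,T_2);L^2_{loc})$, and $E(t)\in[0,\infty]$ does not depend on $t$.
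\end{cor}

\begin{remark}
Theorem \ref{main_ward} is sharp. In Section \ref{sec4} we give a nonconstant distributional solution with $J=I$ for $t\le0$ and $\del J\in L^\infty_tL^{2,\infty}_{x,y}$. It belongs to $W^{1,p}_{loc}$ for every $p<2$.

The theorem also depends on the term $Q_{02}$. Without it, \eqref{ward_null} is the wave map equation, and for $n\ge2$ uniqueness fails even when the energy is bounded. Indeed, the wave maps into $S^2\subset SU(2)$ of \cite{KST} lose a bubble of energy in the weak limit $t\downarrow0$. Shatah's weak solution \cite{shatah} with the limiting data is then a second solution.
\end{remark}

The proofs rest on a result about the non-abelian X-ray transform. Let $A=A_1dx+A_2dy$ and $\Phi$ be $\mathfrak u(n)$ valued, square integrable on $\R^2$, and supported in a closed disc. On almost every line, with unit direction $\lambda$, we can solve
\begin{equation}\label{ode}
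 \lambda\cdot\nabla\Psi+(A(\lambda)+\Phi)\Psi=0,
\end{equation}
with $\Psi=I$ before the line meets the disc. The transform assigns to the oriented line the value of $\Psi$ after it leaves the disc.

\begin{theorem}[Injectivity of the X-ray transform]\label{main_xray}
If two such pairs $(A,\Phi)$ and $(\wt A,\wt\Phi)$ have the same transform on almost every line, then \eqref{gauge} holds for some $g\in H^1_{loc}(\R^2;U(n))$ which equals $I$ outside the disc.
\end{theorem}

For more regular coefficients, results of this kind are due to Novikov \cite{novikov}, Eskin \cite{eskin}, and Paternain, Salo and Uhlmann \cite{PSU}. The space $L^2$ is scale invariant for this problem, and it cannot be enlarged to $L^{2,\infty}$. Indeed, the field $\Phi=2i(1-|z|^2)^{-1/2}I$ has integral $2\pi iI$ over every chord of the unit disc, so its transform is trivial.

The link between Ward's equation and transport along lines is classical \cite{MZ,ward,novikov}. Mason \cite{mason} used holonomies of characteristic data in the same spirit for smooth anti-self-dual fields. From \cite{PSU} we take the plan of showing that a solution of a transport equation is both holomorphic and antiholomorphic in the direction $\lambda$. The bounded integrating factors used there are not available for $L^2$ coefficients, and we replace them with two steps. First we extend the solution meromorphically in $\lambda$. For this we write the Green's function as a quotient of matrix elements of contractions on a fermionic Fock space, an idea suggested by the tau function \cite{SW} and by the diamagnetic bound for fermion determinants \cite{BFS}. Then a logarithmic estimate, uniform in $\lambda$, shows that the extension is bounded. The argument uses the Lax pair, and it does not apply to general null form systems.

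In Section \ref{sec2} we reduce Theorems \ref{main_mono} and \ref{main_xray} to a proposition on a linear transport equation, which is proved in Section \ref{sec3}. Section \ref{sec4} contains the proofs of Theorem \ref{main_ward} and Corollary \ref{energy}, and the counterexample. Two auxiliary lemmas are proved in the appendices.

\section{Weak solutions, reduction to a transport equation}\label{sec2}
We identify vectors in $\R^2$ with complex numbers, and write $\D$ for the open unit disc. Matrices carry the Hilbert--Schmidt norm, and inner products are linear in the first argument.

By \eqref{mono}, the time derivative of each of $A_x,A_y,\Phi$ is a sum of spatial derivatives of $L^2$ functions and an $L^1$ function. The pairings of these fields with a test function on $\{|z|<R\}$ are therefore absolutely continuous in $t$, up to $t=0$. This defines the Cauchy data as distributions. For \eqref{ward}, the trace of $J$ is the usual one. Multiplication by $J\in H^1\cap L^\infty$ shows that \eqref{ward} is equivalent to \eqref{ward_null}. Hence $\Box J\in L^1(\cC)$, and $\del_tJ$ has a trace in the same sense as above.

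For a pair $(A,\Phi)$ on $\R^2$ and $\lambda\in\C$, let
\[
 L_\lambda=\frac{1+\lambda^2}{2}(\del_x+A_1)+\frac{i(1-\lambda^2)}{2}(\del_y+A_2)+\lambda\Phi.
\]
When $|\lambda|=1$, this is $\lambda$ times the operator in \eqref{ode}.

\begin{prop}\label{key}
Let $A_1,A_2,\Phi\in L^2(\R^2;\mathfrak u(d))$, and let $f_\lambda$ be a polynomial in $\lambda$ with coefficients in $L^2(\R^2;\C^d)$. Suppose that $u=u_\lambda(z)\in L^\infty(\R^2\times S^1;\C^d)$ vanishes for $z$ outside a disc, and that
\[
 L_\lambda u_\lambda=f_\lambda\quad\text{in }\mathcal D'(\R^2),\qquad\text{for a.e. }\lambda\in S^1.
\]
Then $u$ has no negative Fourier modes in $\lambda$.
\end{prop}

\begin{cor}\label{const}
Let $(A,\Phi)$ and $(\wt A,\wt\Phi)$ be $\mathfrak u(n)$ valued pairs in $L^2(\R^2)$. Let $U:\R^2\times S^1\to U(n)$ be measurable and equal to $I$ for $z$ outside a disc. If
\begin{equation}\label{inter}
 \lambda\cdot\nabla U+(A(\lambda)+\Phi)U-U(\wt A(\lambda)+\wt\Phi)=0
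\end{equation}
for a.e. $\lambda$, then $U$ does not depend on $\lambda$.
\end{cor}

\begin{proof}
The maps $X\mapsto A_jX-X\wt A_j$ and $X\mapsto\Phi X-X\wt\Phi$ are skew-Hermitian on the space of matrices. With these coefficients and $d=n^2$, Proposition \ref{key} applies to $u=U-I$ and $f_\lambda=-L_\lambda I$. Thus $U$ has no negative modes. The adjoint $U^*$ solves \eqref{inter} with the two pairs exchanged, so $U$ has no positive modes either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_xray}]
The function $U=\Psi\wt\Psi^{-1}$ solves \eqref{inter}, and by hypothesis it equals $I$ outside the disc. Hence $U=g(z)$. The parts of \eqref{inter} which are odd and even in $\lambda$ give $dg+Ag-g\wt A=0$ and $\Phi g=g\wt\Phi$.
\end{proof}

We turn to the monopole equation. For $\omega\in S^1$, set
\[
 T=\del_t+\omega\cdot\nabla,\qquad Y=(i\omega)\cdot\nabla,\qquad p=A_t+A(\omega),\qquad q=A(i\omega)-\Phi,
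\]
where $A(\omega)=\omega_1A_x+\omega_2A_y$. The vector fields $T,Y$ span a null plane. From \eqref{mono} we get $F(\del_t,i\omega)=\omega_1D_x\Phi+\omega_2D_y\Phi$ and $F(\omega,i\omega)=D_t\Phi$. Adding these gives the Lax equation
\begin{equation}\label{lax}
 Tq-Yp+[p,q]=0.
\end{equation}
Take two solutions as in Theorem \ref{main_mono}. We extend both by zero to $t<0$, so that they are defined on $\cC'=\{t+|z|<R\}$.

\begin{lemma}\label{null_planes}
There is a measurable $U:\cC'\times S^1\to U(n)$, equal to $I$ for $t<0$, such that for a.e. $\omega$,
\begin{equation}\label{U_eq}
 TU+pU-U\wt p=0,\qquad YU+qU-U\wt q=0\qquad\text{in }\mathcal D'(\cC').
\end{equation}
\end{lemma}

\begin{proof}
Let $p_\delta,q_\delta,\wt p_\delta,\wt q_\delta$ be mollifications in $z$ at scale $\delta$. We work in $\{t>0,\ t+|z|<R'\}$, with $R'<R$ and $\delta$ small. By \eqref{lax}, $q_\delta$ is absolutely continuous in $t$, and
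\[
 F_\delta:=Tq_\delta-Yp_\delta+[p_\delta,q_\delta]=[p_\delta,q_\delta]-[p,q]_\delta\to0\quad\text{in }L^1.
\]
The same holds for the second solution, and $q_\delta=\wt q_\delta$ at $t=0$.

Solve $TU_\delta+p_\delta U_\delta-U_\delta\wt p_\delta=0$ along the rays of $T$, with $U_\delta=I$ at $t=0$. Then $U_\delta$ is unitary. The error $e_\delta=YU_\delta+q_\delta U_\delta-U_\delta\wt q_\delta$ vanishes at $t=0$ and satisfies
\[
 Te_\delta+p_\delta e_\delta-e_\delta\wt p_\delta=F_\delta U_\delta-U_\delta\wt F_\delta.
\]
The coefficients are skew-Hermitian, so $|e_\delta|$ is at most the integral of $|F_\delta|+|\wt F_\delta|$ along the ray. Thus $e_\delta\to0$ in $L^1$. In the same way, $|U_\delta-U_{\delta'}|$ is at most the integral of $|p_\delta-p_{\delta'}|+|\wt p_\delta-\wt p_{\delta'}|$, so $U_\delta$ converges in $L^1$, uniformly in $\omega$. The extension of $U_\delta$ by $I$ is continuous across $t=0$, and \eqref{U_eq} follows in the limit.
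\end{proof}

\begin{proof}[Proof of Theorem \ref{main_mono}]
We parametrize the light cones $t+|z|=s$ by
\[
 z=\xi^2,\qquad t=s-|\xi|^2,\qquad \xi\in\C,\quad 0<s<R.
\]
Away from $\xi=0$ this is a two-to-one local diffeomorphism, with Jacobian $4|\xi|^2$. It turns the intersections of a light cone with null planes into straight lines. To see this, let $\xi$ move with velocity $\lambda\in S^1$, and write $\xi\bar\lambda=c_1+ic_2$ and $\omega=-\lambda^2$. Then $\dot t=-2c_1$ and $\dot z=2\xi\lambda=-2c_1\omega-2c_2i\omega$, that is,
\[
 \lambda\cdot\nabla_\xi=-2c_1T-2c_2Y.
\]
The same combination of the coefficients is
\[
 B_s(\lambda):=-2c_1p-2c_2q=-2\re(\xi\bar\lambda)A_t+A(2\xi\lambda)+2\im(\xi\bar\lambda)\Phi.
\]
This is real linear in $\lambda$, so $B_s$ is a unitary connection on the $\xi$-plane. It vanishes for $|\xi|^2>s$, and
\[
 \int_0^R\!\!\int|B_s|^2\,d\xi\,ds\lesssim\int_\cC\big(|A|^2+|\Phi|^2\big)<\infty.
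\]
Define $\wt B_s$ likewise. By \eqref{U_eq}, the function $W=U(s-|\xi|^2,\xi^2,-\lambda^2)$ satisfies
\[
 \lambda\cdot\nabla_\xi W+B_s(\lambda)W-W\wt B_s(\lambda)=0
\]
for $\xi\ne0$. The equation holds across $\xi=0$ too, since $W$ is bounded and a cutoff at scale $\delta$ has gradient $O(\delta)$ in $L^1(d\xi)$. It contains no derivative in $s$. Hence for a.e. $s$ it holds in $\mathcal D'(\R^2_\xi)$ for a.e. $\lambda$, and $B_s,\wt B_s\in L^2$. Also $W=I$ for $|\xi|^2>s$.

By Corollary \ref{const}, $W$ does not depend on $\lambda$. Therefore $U=g(t,z)$. Varying $\omega$ in the first equation of \eqref{U_eq} gives $\del_\alpha g+A_\alpha g-g\wt A_\alpha=0$ in $\cC'$, and the second then gives $\Phi g=g\wt\Phi$. Thus $\del g\in L^2(\cC')$. As $g=I$ for $t<0$, its trace at $t=0$ is $I$.
\end{proof}

\section{Proof of the main proposition}\label{sec3}
After a translation and rescaling, we may assume that $|u|\le1$ and that $u$ vanishes outside $B=\{|z|\le1\}$. Then $f_\lambda$ vanishes outside $B$ as well. The values of $A$ and $\Phi$ outside $B$ do not enter the equation, and we set them to zero for now. We work in the square $S=(-\pi,\pi)^2$.

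\subsection{The choice of coefficients outside the disc}
Let $P=i\del_y$ act on $L^2((-\pi,\pi);\C^d)$ with antiperiodic boundary conditions. It has eigenvalues $\eta\in\mathbb Z+\frac12$, with eigenspaces $e^{-i\eta y}\C^d$. Let $\cK$ be the inverse of $\del_x+P$ which integrates the modes $\eta>0$ from $x=-\pi$, and the modes $\eta<0$ from $x=\pi$. Summing a geometric series gives
\[
 \cK g(z)=\frac1{4\pi}\int_S\frac{g(z')}{\sinh\frac{z-z'}{2}}\,dx'dy'.
\]
By the Hardy--Littlewood--Sobolev inequality, $\cK$ maps $L^{4/3}(S)$ to $L^4(S)$. For a matrix function $\alpha\in L^2(S)$, the operator $\cK\alpha:v\mapsto\cK(\alpha v)$ therefore has norm $O(\|\alpha\|_{L^2})$ on $L^4(S)$. It is compact when $\alpha$ is bounded, because $\cK$ is convolution with an integrable kernel. By approximation it is always compact.

\begin{lemma}\label{generic}
One can choose $A_1,A_2\in L^2$ on the annulus $O=\{1<|z|<2\}$ so that, with $\alpha=A_1+iA_2$, the operator $1+\cK\alpha$ is invertible on $L^4(S)$.
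\end{lemma}

\begin{proof}
Every complex matrix has the form $A_1+iA_2$ with $A_j$ skew-Hermitian, so $\alpha$ is arbitrary on $O$. Choose it to minimize $k=\dim\ker(1+\cK\alpha)$, and suppose that $k>0$. Let $v_1,\dots,v_k$ be a basis of the kernel. The index is zero, so the annihilator of the range has a basis $\ell_1,\dots,\ell_k\in L^{4/3}$, for the bilinear pairing.

Let $\beta\in L^2(O)$. By the Lyapunov--Schmidt reduction, for small $\epsilon$ the kernel of $1+\cK(\alpha+\epsilon\beta)$ is isomorphic to the kernel of a $k\times k$ matrix with entries $\epsilon\int\ell_i^T\cK(\beta v_j)+O(\epsilon^2)$. By minimality this matrix is zero. The integral kernel of $\cK$ is odd, so $w=\cK\ell_1$ satisfies $\int w^T\beta v_1=0$ for all $\beta$. Hence $|w||v_1|=0$ a.e. on $O$.

On the other hand, $\ell_1$ annihilates the range, which means that $\ell_1=\alpha^Tw$. Thus $v_1$ and $w$ are nonzero $L^4$ solutions in $S$ of
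\[
 (\del_x+i\del_y+\alpha)v_1=0,\qquad(\del_x+i\del_y-\alpha^T)w=0.
\]
By Lemma \ref{frames}, both are nonzero almost everywhere, a contradiction.
\end{proof}

We fix this choice for the rest of the section.

\subsection{The Fock space}
For a positive integer $N$, let $h_N$ be the span of the modes $|\eta|<N$, and let $\Pi_N$ be the orthogonal projection onto it. Let $\Pi^\pm$ project $h_N$ onto the modes $\pm\eta>0$. For a matrix function $V(y)$ we write $V_N=\Pi_NV\Pi_N$.

The exterior algebra $\bigwedge h_N$ is a finite dimensional Hilbert space. The operators $c(v)=v\wedge\cdot\,$ on it satisfy
\begin{equation}\label{car}
 c(\ell)^*c(v)+c(v)c(\ell)^*=\la v,\ell\ra,\qquad\|c(v)\|=\|v\|.
\end{equation}
An operator $X$ on $h_N$ extends to a derivation $d\Gamma(X)$ of $\bigwedge h_N$, and we put
\[
 \widehat X=d\Gamma(X)-\tr(\Pi^-X).
\]
The map $X\mapsto\widehat X$ is linear and commutes with taking adjoints, and $[\widehat X,c(v)]=c(Xv)$. Let $\Omega$ be the wedge product of an orthonormal basis of $\Pi^-h_N$. Then $\widehat P\Omega=0$. By Lemma \ref{LT}, every Hermitian $b\in L^2(-\pi,\pi)$ satisfies
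\begin{equation}\label{lower}
 \widehat P+\widehat{b_N}\ge-C_0\|b\|_{L^2}^2,
\end{equation}
with $C_0$ independent of $N$.

For $\kappa\in\C$ and a matrix function $V\in L^2(S)$, define a propagator by
\[
 \del_x\cU^{\kappa,V}(x,x')=-\big(\kappa\widehat P+\widehat{V_N}(x)\big)\cU^{\kappa,V}(x,x'),\qquad\cU^{\kappa,V}(x',x')=1.
\]
If $\re\kappa>0$ and the Hermitian part of $V$ is $(\re\kappa)b$, then \eqref{lower} gives
\begin{equation}\label{growth}
 \|\cU^{\kappa,V}(x,x')\|\le\exp\Big(C_0\re\kappa\int_{x'}^x\|b(x'',\cdot)\|^2_{L^2}\,dx''\Big),\qquad x\ge x'.
\end{equation}

Now write $L_\lambda=\frac{1+\lambda^2}{2}(\del_x+\kappa P+V)$, where
\[
 \kappa=\frac{1-\lambda^2}{1+\lambda^2},\qquad\nu=\frac{2\lambda}{1+\lambda^2},\qquad V=A_1+i\kappa A_2+\nu\Phi.
\]
The Hermitian part of $V$ is $(\re\kappa)iA_2+(\im\nu)i\Phi$. For $\lambda\in\D$,
\[
 |\im\nu|=\frac{2|\im\lambda|(1-|\lambda|^2)}{|1+\lambda^2|^2}\le\frac{1-|\lambda|^4}{|1+\lambda^2|^2}=\re\kappa.
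\]
Thus \eqref{growth} applies with $|b|\le|A_2|+|\Phi|$. Let $m(x)=C_0\int(|A_2|+|\Phi|)^2\,dy$, which is integrable in $x$, and set
\[
 \cU_\lambda(x,x')=\exp\Big(-\kappa\int_{x'}^xm\Big)\cU^{\kappa,V}(x,x'),\qquad\tau_N(\lambda)=\la\cU_\lambda(\pi,-\pi)\Omega,\Omega\ra.
\]
These are holomorphic in $\lambda\ne\pm i$. For $x\ge x'$ and $\lambda\in\overline\D\setminus\{\pm i\}$, the operator $\cU_\lambda(x,x')$ is a contraction. In particular $|\tau_N|\le1$ there.

\begin{lemma}\label{nondeg}
$\liminf_{N\to\infty}|\tau_N(0)|>0$.
\end{lemma}

\begin{proof}
At $\lambda=0$ we have $\kappa=1$ and $V=\alpha$. Consider the entire functions
\[
 \Delta_N(\zeta)=\la\cU^{1,\zeta\alpha}(\pi,-\pi)\Omega,\Omega\ra.
\]
Then $\tau_N(0)=e^{-\int m}\Delta_N(1)$ and $\Delta_N(0)=1$. By \eqref{growth}, $|\Delta_N(\zeta)|\le\exp(C_0|\zeta|^2\|\alpha\|_{L^2}^2)$. If the lemma fails, the theorems of Montel and Hurwitz give zeros $\zeta_N\to1$ of $\Delta_N$ along a subsequence.

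Up to a nonzero scalar, $\cU^{1,\zeta\alpha}(\pi,-\pi)$ is the exterior power of the propagator $G$ of $\del_x+P+\zeta\alpha_N$ on $h_N$. So $\Delta_N(\zeta)$ is a nonzero multiple of the determinant of $\Pi^-G$ on $\Pi^-h_N$. Hence there is a nonzero solution of
\[
 (\del_x+P+\zeta_N\alpha_N)v_N=0,\qquad\Pi^+v_N(-\pi)=0,\qquad\Pi^-v_N(\pi)=0.
\]
Equivalently, $v_N=-\zeta_N\Pi_N\cK(\alpha v_N)$. Normalize $v_N$ in $L^4(S)$. The operator $\cK\alpha$ is compact, and $\Pi_N\to1$ strongly on $L^4(S)$ by the theorem of M. Riesz. So a subsequence of $v_N$ converges in $L^4$ to a nonzero element of $\ker(1+\cK\alpha)$. This contradicts Lemma \ref{generic}.
\end{proof}

\subsection{The meromorphic extension}

\begin{lemma}\label{mero}
There are bounded holomorphic functions $\tau:\D\to\C$ and $w:\D\to L^2(S)$ whose boundary values satisfy $\tau(\lambda)u_\lambda=w(\lambda)$ a.e. on $S^1$. Moreover, $\tau(0)\ne0$, and $w(\lambda)\in L^\infty_xL^2_y$ for all $\lambda\in\D$.
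\end{lemma}

\begin{proof}
Let $v:[-\pi,\pi]\to h_N$ be absolutely continuous with $v(\pm\pi)=0$, and put $g=(\del_x+\kappa P+V_N)v$. We write $\cU=\cU_\lambda$. Since $[\widehat X,c(v)]=c(Xv)$,
\[
 \frac{d}{dx'}\Big(\cU(x_2,x')c(v(x'))\cU(x',x_1)\Big)=\cU(x_2,x')c(g(x'))\cU(x',x_1).
\]
Integrating over $[-\pi,x]$ and over $[x,\pi]$, we get
\begin{align*}
 c(v(x))\cU(x,-\pi)&=\int_{-\pi}^x\cU(x,x')c(g(x'))\cU(x',-\pi)\,dx',\\
 \cU(\pi,x)c(v(x))&=-\int_x^\pi\cU(\pi,x')c(g(x'))\cU(x',x)\,dx'.
\end{align*}
Now insert the identity \eqref{car} for $v(x)$ between the two factors of $\cU(\pi,-\pi)=\cU(\pi,x)\cU(x,-\pi)$. This yields
\begin{equation}\label{green}
 \tau_N(\lambda)v(x)=\int_{-\pi}^\pi G_N(\lambda;x,x')g(x')\,dx',
\end{equation}
where the operator $G_N$ on $h_N$ is defined by
\[
 \la G_Ne,\ell\ra=\begin{cases}
 \phantom{-}\la\cU(\pi,x)c(\ell)^*\cU(x,x')c(e)\cU(x',-\pi)\Omega,\Omega\ra,&x'<x,\\
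 -\la\cU(\pi,x')c(e)\cU(x',x)c(\ell)^*\cU(x,-\pi)\Omega,\Omega\ra,&x'>x.
 \end{cases}
\]
Every propagator here runs in the direction of increasing $x$. Hence $\|G_N\|\le1$ for $\lambda\in\overline\D\setminus\{\pm i\}$, and $G_N$ is holomorphic in $\lambda$. It follows that
\[
 w_N(\lambda)=\int_{-\pi}^\pi G_N(\lambda;\cdot,x')\Pi_Nf_\lambda(x')\,dx'
\]
is holomorphic, and bounded in $L^\infty_xL^2_y$ uniformly in $N$ and in these $\lambda$.

Let $\sigma_N$ be the Fej\'er mean in $y$ of degree $N-1$, conjugated by $e^{iy/2}$. It has range in $h_N$ and commutes with $P$. It is a contraction on $L^2$ and on $L^\infty$, and it tends to $1$ strongly on $L^2$. For a.e. $\lambda\in S^1$ we can take $v=\sigma_Nu_\lambda$ in \eqref{green}. With $F=\frac{2}{1+\lambda^2}f_\lambda$, we then have $g=\Pi_NF+r_N$, where
\[
 r_N=(\sigma_N-\Pi_N)(F-Vu_\lambda)+\Pi_NV(\sigma_Nu_\lambda-u_\lambda).
\]
Since $u$ is bounded and $V\in L^2$, dominated convergence gives $r_N\to0$ in $L^2(S)$. Also $|1+\lambda^2|\,\|r_N\|_{L^2}$ is bounded uniformly in $N$ and $\lambda$. Therefore
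\[
 \tfrac12(1+\lambda^2)\tau_N(\lambda)u_\lambda-w_N(\lambda)\to0\qquad\text{in }L^2(S\times S^1).
\]
Along a subsequence, $\frac12(1+\lambda^2)\tau_N$ and $w_N$ converge weakly in the Hardy spaces $H^2(\D)$ and $H^2(\D;L^2(S))$. Their limits $\tau$ and $w$ inherit the uniform bounds and satisfy $\tau u=w$ on $S^1$. By Lemma \ref{nondeg}, $\tau(0)\ne0$.
\end{proof}

A bounded holomorphic function with zero boundary values vanishes identically. Pairing with test functions, we conclude that $w(\lambda)$ is supported in $B$ and that $L_\lambda w(\lambda)=\tau(\lambda)f_\lambda$, for all $\lambda\in\D$. Let $\D'$ be $\D$ with the zeros of $\tau$ removed. For $\lambda\in\D'$ we define $u_\lambda=w(\lambda)/\tau(\lambda)$, so that
\begin{equation}\label{inside}
 L_\lambda u_\lambda=f_\lambda,\qquad\operatorname{supp}u_\lambda\subset B,\qquad u_\lambda\in L^\infty_xL^2_y.
\end{equation}

\subsection{The logarithmic estimate}
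The function $\tau$ may have zeros and a singular inner factor. The next bound shows that neither affects $u$.

\begin{lemma}\label{log}
$\displaystyle\sup_{\lambda\in\D'}\int\log(1+|u_\lambda|^2)\,dxdy<\infty$.
\end{lemma}

\begin{proof}
Fix $\lambda\in\D'$. The principal part $Z=\frac{1+\lambda^2}{2}\del_x+\frac{i(1-\lambda^2)}{2}\del_y$ of $L_\lambda$ is elliptic. Its fundamental solution is $O(|z|^{-1})$, so it has norm $O(|x|^{-3/4})$ in $L^4_y$. By \eqref{inside}, $Zu_\lambda\in L^2_xL^1_y$. Young's inequality in $y$ and the Hardy--Littlewood--Sobolev inequality in $x$ give $u_\lambda\in L^4$.

The vector $v=(1,u_\lambda)\in\C^{1+d}$ solves a homogeneous system $Zv+\beta v=0$. The matrix $\beta$ has zero first row, and $\|\beta\|_{L^2}\le C$ with $C$ independent of $\lambda$. Let $\bar Z$ be the conjugate vector field, and let $\gamma=\la Zv,v\ra/|v|^2$, so that $|\gamma|\le|\beta|$. We claim that
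\begin{equation}\label{subsol}
 Z\bar Z\log|v|^2\ge2\re\bar Z\gamma-|\beta|^2\qquad\text{in }\mathcal D'(\R^2).
\end{equation}
Suppose first that $v$ and $\beta$ are smooth. Differentiation gives
\[
 \bar Z\log|v|^2=\frac{\la\bar Zv,v\ra}{|v|^2}+\bar\gamma,\qquad
 Z\frac{\la\bar Zv,v\ra}{|v|^2}-\bar Z\gamma=\frac{|(\bar Zv)^\perp|^2-|(Zv)^\perp|^2}{|v|^2},
\]
where $\perp$ denotes the component orthogonal to $v$. As $|Zv|\le|\beta||v|$, this proves \eqref{subsol}.

In general, Lemma \ref{frames} gives $v=\chi_\beta h$ with $Zh=0$ on any sufficiently small disc, where we have cut $\beta$ off to that disc. Approximate $\beta$ in $L^2$ by smooth matrices $\beta_j$ supported in the disc, with zero first row. The vectors $v_j=\chi_{\beta_j}h$ are smooth, have first component $1$, solve $Zv_j+\beta_jv_j=0$, and tend to $v$ in $L^4_{loc}$. Each term of \eqref{subsol} passes to the limit in distributions, which proves the claim.

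Test \eqref{subsol} with a fixed $\varphi\in C_c^\infty(\R^2)$ such that $\varphi\ge0$ and $\varphi=4-|z|^2$ near $B$. The function $\log|v|^2$ is nonnegative and supported in $B$, where $-Z\bar Z\varphi=1+|\lambda|^4\ge1$. Thus
\[
 \int\log|v|^2\le\int\big(2|\beta||\bar Z\varphi|+|\beta|^2\varphi\big),
\]
and the right side is bounded independently of $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Consider
\[
 M(\lambda)=\int_B\log^+|u_\lambda|\,dxdy,\qquad\lambda\in\D'.
\]
It is continuous, because $\log^+$ is Lipschitz. Near any point of $\D'$, the Taylor series of $u_\lambda$ converges absolutely in $L^2$, and hence for a.e. $z$. So $M$ is an integral of subharmonic functions, and is subharmonic. By Lemma \ref{log} it is bounded. It therefore extends subharmonically across the isolated points of $\D\setminus\D'$.

By Fatou's theorem, $w(r\lambda)\to w(\lambda)$ in $L^2$ and $\tau(r\lambda)\to\tau(\lambda)\ne0$ as $r\uparrow1$, for a.e. $\lambda\in S^1$. Since $|u|\le1$ on $S^1$, we get $M(r\lambda)\to0$ for a.e. $\lambda\in S^1$. The Poisson inequality on the circles of radius $r$, with dominated convergence, now gives $M\equiv0$.

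Thus $|u_\lambda|\le1$ for all $\lambda\in\D'$, and the singularities at the zeros of $\tau$ are removable. So $u$ is the boundary value of a bounded holomorphic function from $\D$ to $L^2$, and it has no negative modes.
\end{proof}

\section{The Ward wave map problem: uniqueness, energy and sharpness}\label{sec4}
Any unitary $J\in H^1$ satisfies, in distributions,
\begin{equation}\label{MC}
 \del_\alpha a_\beta-\del_\beta a_\alpha+[a_\alpha,a_\beta]=0.
\end{equation}
Hence \eqref{ward} is equivalent to the conservation law
\begin{equation}\label{cons}
 (\del_t-\del_y)(a_t+a_y)=\del_xa_x.
\end{equation}
Define
\begin{equation}\label{ward_gauge}
 A_t=A_y=\tfrac12(a_t+a_y),\qquad A_x=\Phi=\tfrac12a_x.
\end{equation}
The second equation of \eqref{mono} is then \eqref{cons}. The first and third both read
\[
 (\del_t+\del_y)a_x-\del_x(a_t+a_y)+[a_t+a_y,a_x]=0,
\]
which follows from \eqref{MC}. So \eqref{ward_gauge} is a weak solution of \eqref{mono}.

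\begin{proof}[Proof of Theorem \ref{main_ward}]
Let $J,\wt J$ have the same data. We first check that $a_\alpha$ and $\wt a_\alpha$ have the same traces. Near $t=0$, the map $J$ is continuous in $t$ with values in $H^{1/2}_{loc}$. For a test function $\varphi$ and $j=x,y$, the expression $\int\la a_j,\varphi\ra=\int\la\del_jJ,J\varphi\ra$ is continuous on $H^{1/2}_{loc}$. So the traces of $a_x,a_y$ are determined by $J|_{t=0}$.

For $a_t$, take $\chi\in H^1\cap L^\infty(\cC)$ vanishing near the lateral boundary, and put
\[
 \Lambda_J(\chi)=\int_\cC\big(-\la\del_tJ,\del_t\chi\ra+\la\nabla J,\nabla\chi\ra-\la\Box J,\chi\ra\big).
\]
For smooth $\chi$, this is the pairing of $\del_tJ|_{t=0}$ with $\chi|_{t=0}$. Since $\Box J\in L^1$, the functional $\Lambda_J$ is continuous along uniformly bounded sequences which converge in $H^1$. By approximation, $\Lambda_J=\Lambda_{\wt J}$, and $\Lambda_J(\chi)=0$ whenever $\chi$ has zero trace. Therefore $\Lambda_J(J\varphi)=\Lambda_{\wt J}(\wt J\varphi)$ for smooth $\varphi$ vanishing near the lateral boundary. By \eqref{ward_null},
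\[
 \Lambda_J(J\varphi)=\int_\cC\big(-\la a_t,\del_t\varphi\ra+\la a_x,\del_x\varphi\ra+\la a_y,\del_y\varphi\ra-\la[a_t,a_y],\varphi\ra\big).
\]
By \eqref{ward}, this is the pairing of $a_t|_{t=0}$ with $\varphi|_{t=0}$. So the traces of $a_t$ and $\wt a_t$ agree.

Theorem \ref{main_mono} now applies to the two monopoles \eqref{ward_gauge}. Both have $A_t-A_y=0$, so \eqref{gauge} gives $(\del_t-\del_y)g=0$. As $g|_{t=0}=I$, we have $g=I$ in $\cC$. Thus $a_t+a_y=\wt a_t+\wt a_y$, which says that $(\del_t+\del_y)(J\wt J^{-1})=0$. Since $J=\wt J$ at $t=0$, the two maps are equal in $\cC$.
\end{proof}

Equation \eqref{ward} is invariant under translations and under $(t,y)\mapsto(-t,-y)$. So Theorem \ref{main_ward} holds in every cone, in both directions of time.

\begin{proof}[Proof of Corollary \ref{energy}]
We begin with a compactness construction in the spirit of \cite{shatah}. Let $J_0:\R^2\to U(n)$ and $J_1$ satisfy $\nabla J_0\in L^2$ and $J_0^{-1}J_1\in L^2(\R^2;\mathfrak u(n))$. Let $\rho_\delta$ be an even mollifier. Consider the following system for $(a_x,a_y,v)$, in which $a_t$ stands for $\rho_\delta*v$:
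\[
 \del_ta_j=\del_ja_t+[a_j,a_t]\quad(j=x,y),\qquad\del_tv=\rho_\delta*\big(\del_xa_x+\del_ya_y+[a_t,a_y]\big).
\]
We take $a_j=J_0^{-1}\del_jJ_0$ and $v=J_0^{-1}J_1$ at $t=0$. This is a locally Lipschitz ODE in $L^2$. It conserves the $L^2$ norm, so it has a global solution. Define $J^\delta$ by $\del_tJ^\delta=J^\delta a_t$ and $J^\delta(0)=J_0$. Then $(J^\delta)^{-1}\del_jJ^\delta=a_j$, since both sides solve the same linear ODE.

Along a sequence $\delta\to0$, the maps $J^\delta$ converge in $L^2_{loc}$, locally uniformly in $t$, to a map $J$. The fields $a_\alpha$ converge weakly to $J^{-1}\del_\alpha J$, and $v$ has the same weak limit as $a_t$. As $\del_tv$ is bounded in $H^{-2}$, the weak convergence holds at every time, and $\del J$ is weakly continuous in $L^2$. The only nonlinear term in the equation for $v$ equals $\del_ya_t-\del_ta_y$, so the limit solves \eqref{cons}. Thus $J$ is a global weak solution with data $(J_0,J_1)$, and $E(t)\le E(0)$ for all $t$.

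By Theorem \ref{main_ward}, this solution coincides with the one constructed from its own data at any other time. Hence $E$ is constant. Together with weak continuity, this gives $\del J\in C(\R;L^2)$.

Now let $J$ be as in the corollary. For a.e. $t_0$, its data at $t_0$ have finite energy on each disc $|z|<R$. Extend $J(t_0)$ outside the disc by the inversion $z\mapsto R^2/\bar z$, and $\del_tJ(t_0)$ by zero. The new data have finite energy. By Theorem \ref{main_ward}, $J$ agrees with the corresponding global solution for $|z|+|t-t_0|<R$. Since $R$ is arbitrary, $\del J$ is continuous in $L^2_{loc}$. If $E$ is finite at some time, then $J$ is the solution constructed from the data at that time, and $E$ is constant.
\end{proof}

It remains to show that $L^2$ cannot be replaced by weak $L^2$.

\begin{prop}
There is a nonconstant map $J:\R^{1+2}\to U(n)$, with $J=I$ for $t\le0$ and $\del J\in L^\infty_tL^{2,\infty}_{x,y}$, which solves both \eqref{ward} and \eqref{cons} in distributions.
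\end{prop}

\begin{proof}
For $r=|z|<t$, let
\[
 \zeta=\frac{y+ix}{t+\sqrt{t^2-r^2}}\in\D,\qquad h(\zeta)=\frac{(2\zeta-1)(2-\zeta)}{(2\zeta+1)(2+\zeta)},\qquad J=\frac{h(\zeta)}{|h(\zeta)|}I,
\]
and let $J=I$ elsewhere. On $|\zeta|=1$ we have $h=|2-\zeta|^2/|2+\zeta|^2>0$, so $J$ is continuous across the light cone, away from its vertex. It is singular on the two rays $\zeta=\pm\frac12$, that is, $x=0$, $y=\pm\frac45t$. For $r<t$,
\[
 |\del J|\lesssim\big(t(t-r)\big)^{-1/2}+|z-\tfrac45it|^{-1}+|z+\tfrac45it|^{-1},
\]
which is bounded in $L^{2,\infty}$ uniformly in $t$.

The commutator in \eqref{ward} vanishes pointwise. Inside the cone we have $a_\alpha=i(\del_\alpha\theta)I$ locally, with $\theta=\arg h$. This function is homogeneous of degree zero. It is harmonic in $\zeta$, which is a conformal coordinate on the hyperboloid $t^2-r^2=1$. Hence $\Box\theta=0$ away from the two rays.

Integrate by parts against a test function over the region $t>\delta$, $r<(1-\delta)t$, $|\zeta\pm\frac12|>\delta$. The boundary term on $t=\delta$ is $O(\delta)$ by scaling. On $r=(1-\delta)t$, homogeneity shows that the conormal derivative is
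\[
 \theta_r+(1-\delta)\theta_t=\big(1-(1-\delta)^2\big)\theta_r=O(\delta^{1/2}/t).
\]
On the circles $|\zeta\pm\frac12|=\delta$ the normal derivative of $\theta$ is bounded, so these contribute $O(\delta)$. Letting $\delta\to0$ proves \eqref{ward}.

Finally, on each plane $x=\text{const}\ne0$, the map $J$ has a continuous single valued phase in $W^{1,1}_{loc}$. Thus $\del_ta_y=\del_ya_t$, and \eqref{cons} follows from \eqref{ward}.
\end{proof}

\appendix

\section{The lower bound on Fock space}\label{appA}
The following is a Lieb--Thirring inequality relative to the filled negative modes. The splitting into blocks follows Frank, Lewin, Lieb and Seiringer \cite{FLLS}, and the diagonal blocks are treated by Rumin's method \cite{rumin}.

\begin{lemma}\label{LT}
Inequality \eqref{lower} holds with a constant $C_0$ which depends only on $d$.
\end{lemma}

\begin{proof}
Let $\Psi\in\bigwedge h_N$ be a unit vector, and define the operator $\gamma$ on $h_N$ by $\tr(X\gamma)=\la d\Gamma(X)\Psi,\Psi\ra$. Then $\la\gamma v,v\ra=\|c(v)^*\Psi\|^2$, so $0\le\gamma\le1$. Put $q=\gamma-\Pi^-$, so that $\la\widehat X\Psi,\Psi\ra=\tr(Xq)$. The operators $q^+=\Pi^+q\Pi^+$ and $q^-=-\Pi^-q\Pi^-$ lie between $0$ and $1$, and
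\[
 e:=\tr(Pq)=\tr\big(|P|(q^++q^-)\big)\ge0.
\]
It suffices to prove that $|\tr(b_Nq)|\le C\|b\|_{L^2}\sqrt e$, since then $e+\tr(b_Nq)\ge-\frac14C^2\|b\|_{L^2}^2$.

We start with the off-diagonal blocks. The inequality $\gamma^2\le\gamma$ is the same as $q^2\le q^++q^-$. Writing $q_{\eta\eta'}$ for the $d\times d$ entries of $q$, we get
\[
 \sum_{\eta>0>\eta'}(\eta-\eta')|q_{\eta\eta'}|^2\le\tr(|P|q^2)\le e.
\]
An integer $k\ge1$ has at most $k$ representations as $\eta-\eta'$ with $\eta>0>\eta'$. If $b_k$ are the Fourier coefficients of $b$, the Cauchy--Schwarz inequality gives
\[
 \sum_{\eta>0>\eta'}|b_{\eta-\eta'}||q_{\eta\eta'}|\lesssim\|b\|_{L^2}\sqrt e.
\]

For the diagonal blocks, let $\sigma$ be $q^+$ or $q^-$. Let $\delta_y:\C^d\to h_N$ be the adjoint of evaluation at $y$, and set
\[
 \rho(y)=\|\sigma^{1/2}\delta_y\|_{HS}^2,\qquad\rho_s(y)=\|\sigma^{1/2}1_{|P|>s}\delta_y\|_{HS}^2.
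\]
There are at most $4s$ half-integers with $|\eta|\le s$, so $\|1_{|P|\le s}\delta_y\|_{HS}^2\le sd$. Thus $\sqrt{\rho_s}\ge\sqrt\rho-\sqrt{sd}$, and $\rho_s\ge\rho/4$ for $s\le\rho/(4d)$. It follows that
\[
 e\ge\tr(|P|\sigma)=\int_{-\pi}^\pi\int_0^\infty\rho_s\,ds\,dy\ge\frac1{16d}\int_{-\pi}^\pi\rho^2\,dy.
\]
Therefore $|\tr(b_N\sigma)|\le\int|b|\rho\le4\sqrt d\,\|b\|_{L^2}\sqrt e$.
\end{proof}

\section{Cauchy--Riemann systems with $L^2$ coefficients}\label{appB}
We record the form of the classical similarity principle used in Section \ref{sec3}. Let $Z$ be an elliptic complex vector field on $\R^2$ with constant coefficients. After a linear change of variables it is a multiple of $\bar\del$.

\begin{lemma}\label{frames}
There is $\epsilon=\epsilon(Z)>0$ with the following property. For each matrix function $\beta$ supported in a given disc, with $\|\beta\|_{L^2}<\epsilon$, there is an a.e. invertible $\chi_\beta\in I+L^4(\R^2)$ which solves $Z\chi_\beta+\beta\chi_\beta=0$, such that:
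\begin{enumerate}
 \item[(a)] $\chi_\beta-I\in L^4$ depends continuously on $\beta\in L^2$, and is smooth if $\beta$ is smooth. If the first row of $\beta$ vanishes, so does that of $\chi_\beta-I$.
 \item[(b)] Every $L^4_{loc}$ solution of $Zv+\beta v=0$ in the disc has the form $v=\chi_\beta h$ with $Zh=0$.
\end{enumerate}
Consequently, for any $\beta\in L^2$, an $L^4_{loc}$ solution on a connected open set is either zero or nonzero almost everywhere.
\end{lemma}

\begin{proof}
Convolution with the fundamental solution $E$ of $Z$ maps $L^{4/3}$ to $L^4$. For small $\epsilon$, Neumann series in $L^4$ therefore give solutions of
\[
 \chi=I-E*(\beta\chi),\qquad\psi=I+E*(\psi\beta).
\]
Take $\chi_\beta=\chi$. Part (a) follows from the series and from elliptic regularity.

By the Calder\'on--Zygmund inequality, $\chi$, $\psi$ and $v$ lie in $W^{1,4/3}_{loc}\cap L^4_{loc}$, so the product rule applies to any two of them. It gives $Z(\psi\chi)=0$. As $\psi\chi-I\in L^2+L^4$, Liouville's theorem shows that $\psi\chi=I$. The product rule also gives $Z(\psi v)=0$, which is (b).

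For the last assertion, cut $\beta$ off to small discs. On each of them, $h$ either vanishes identically or has isolated zeros. By connectedness, the same alternative holds on all of them.
\end{proof}

\end{document}
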